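\documentclass[11pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\title{On spectral quasimorphisms in the plane and the non-perfectness of $\Diff(\R^2,\omega)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
McDuff proved in 1980 that the group of volume-preserving diffeomorphisms of $\R^n$ is perfect for $n\geq 3$. We show that this fails for $n=2$: the time-one map of the Hamiltonian $(x^2+y^2)^2$ is not a product of commutators, even of area-preserving homeomorphisms. We also prove a sharp Milnor--Wood inequality for area-preserving actions of surface groups on the plane. Both results come from differences of Lagrangian spectral quasimorphisms that vanish on a large subgroup. We bound their defect using the Floer strips that cross a neck around the origin exactly once.
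\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Commutators of area-preserving maps}

Let $\omega$ be the standard area form on $\R^2$. We write $\Diff(\R^2,\omega)$ and $\Homeo(\R^2,\omega)$ for the groups of all diffeomorphisms and of all homeomorphisms that preserve area and orientation. No condition is imposed at infinity.

A group is perfect if each of its elements is a product of commutators. In \cite{McD}, McDuff showed that the group of all diffeomorphisms of $\R^n$ preserving a volume form is perfect when $n\geq 3$. Her theorem leaves out the standard plane, and to our knowledge this case has remained open. The Calabi homomorphism gives no obstruction. Indeed, if $\psi$ has compact support and $t$ is a long translation, then $\psi$ is the commutator of $\prod_{n\geq0}t^n\psi t^{-n}$ and $t$.

For a plane of \emph{finite} area, the answer follows from the work on the simplicity conjecture \cite{CGHS,CGHMSS22,CGHMSSsub}. There, Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith use link spectral invariants to build quasimorphisms of uniformly bounded defect on $\Homeo(S^2,\omega)$. These are unbounded on a twist that is smooth away from one pole, so this twist is not a product of commutators. The argument does not carry over to infinite area by exhaustion. A link fills the whole sphere, so its invariant sees the region where the maps are cut off, and nothing is known about the maps there.

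Are $\Diff(\R^2,\omega)$ and $\Homeo(\R^2,\omega)$ perfect? We show that they are not. Use polar coordinates $p=\pi(x^2+y^2)$ and $\theta\in\R/\Z$. For a smooth function $h\colon(0,\infty)\to\R$, the \emph{twist}
\[\tau_h(p,\theta)=(p,\theta+h'(p))\]
is the time-one map of $h(p)$. It extends to an element of $\Homeo(\R^2,\omega)$.

\begin{thm}\label{thm:perfect}
There is a homomorphism $\Homeo(\R^2,\omega)\to\R^\N/\ell^\infty$ whose restriction to $\Diff(\R^2,\omega)$ is surjective. In particular, neither group is perfect. Moreover, if $\tau_h$ is a product of commutators in $\Homeo(\R^2,\omega)$, then $h(p)=O(p)$ as $p\to\infty$.
\end{thm}

The growth rate is optimal, since a linear $h$ generates a rotation and $\mathrm{SL}_2(\R)$ is perfect.

\subsection{Euler numbers and the Milnor--Wood inequality}

Let $\Sigma_g$ be the closed oriented surface of genus $g\geq1$. An orientation-preserving action of $\pi_1(\Sigma_g)$ on the plane defines a flat bundle over $\Sigma_g$, which has an Euler number $e$. For linear actions, Milnor \cite{Mil} proved that $|e|\leq g-1$. For actions on the circle, Wood \cite{Wood} proved that $|e|\leq 2g-2$.

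No such bound holds for general actions on the plane. Calegari \cite{Cal04} showed that every integer is the Euler number of a smooth action when $g\geq2$. When $g=1$, he showed that $e=0$ for $C^1$ actions, whereas continuous actions realise every integer. More recently, Fournier-Facio, Monod and Nariman \cite{FMN} proved that the full homeomorphism and diffeomorphism groups of $\R^n$ have trivial bounded cohomology. An invariant area restores the inequality.

\begin{thm}\label{thm:MW}
Let $g\geq 1$.
\begin{enumerate}[label=(\roman*)]
\item Every homomorphism $\pi_1(\Sigma_g)\to\Homeo(\R^2,\omega)$ satisfies $|e|\leq 2g-2$. Every integer in this range is attained by a homomorphism into $\Diff(\R^2,\omega)$.
\item Every action of $\pi_1(\Sigma_g)$ by diffeomorphisms of an open disc preserving an area form of finite total area satisfies $e=0$.
\end{enumerate}
\end{thm}

As far as we know, no bound in (i) was previously known, even for smooth actions. For diffeomorphisms that extend smoothly to the closed disc, (ii) follows from Tsuboi's relation between the Euler class and the Calabi invariant \cite{Tsu}.

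Theorem \ref{thm:MW} has a consequence in dimension three. Call a flow on a closed $3$-manifold \emph{product covered} if its lift to the universal cover is smoothly conjugate to the vertical flow on $\R^2\times\R$.

\begin{coro}\label{coro:flows}
The Euler class of the normal bundle of a volume-preserving, product covered flow on a closed oriented $3$-manifold lies in the dual unit ball of the Thurston norm.
\end{coro}

Calegari \cite{Cal06} obtained this conclusion for quasigeodesic flows on hyperbolic manifolds, which need not preserve volume.

\subsection{Quasimorphisms and necks}

Our use of quasimorphisms that vanish on a subgroup follows Serraille and Trifa \cite{ST}, who prove that a linear combination of link quasimorphisms vanishes on the stabiliser of an equator. (The equator conjecture, which motivated them, has since been proved by Polterovich and Shelukhin \cite{PS}.) They cut the sphere along a neck and sort Floer strips by their multiplicity at a point of the neck. The contribution of the crossing strips is determined from an unperturbed model. The outcome is a cycle of controlled action representing the fundamental class. This gives an inequality in one direction only, which is enough after homogenisation.

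Our argument for the circle $\{p=s\}$, with a neck around the origin, resembles this scheme. In \cite{ST}, one has to show that the crossing strips do not spoil a given cycle. Here they \emph{produce} the cycle, starting from a representative of the point class. It follows that the spectral quasimorphism of this circle has defect at most $s$, however far the Hamiltonians are supported. The difference of two such quasimorphisms vanishes on all maps that are trivial between the two circles. It therefore ignores cut-offs. With a single circle, no stretching of the neck is needed.

Several other ingredients have known sources. The homogenised invariants are those of Viterbo \cite{Vit} and of Monzner, Vichery and Zapolsky \cite{MVZ}. For curves in a \emph{bounded} annulus, a bound on the spectral norm is the circle case of Viterbo's conjecture, proved by Shelukhin \cite{She1}. Our Lemma \ref{lem:neck} is a one-sided version of that bound. The operator in its proof is closely related to those of \cite{She2}, and to the basepoint actions of Heegaard Floer theory \cite{Zem}. The passage to homeomorphisms follows Entov, Polterovich and Py \cite{EPP}. The idea of turning a sequence of quasimorphisms into a homomorphism is taken from \cite{CGHMSSsub}.

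\subsection{Structure of the paper}

Section \ref{sec:prelim} contains our conventions, and Section \ref{sec:spec} the known facts on spectral invariants that we need. In Section \ref{sec:proof}, we deduce both theorems from two lemmas, whose proofs occupy Section \ref{sec:neck}. Section \ref{sec:conseq} gives applications and open questions. An approximation lemma is proved in the Annex.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations, lifts and Euler numbers}

Let $\A=\R^2\setminus\{0\}=(0,\infty)\times\R/\Z$, on which $\omega=dp\wedge d\theta$. Hamiltonian vector fields are defined by $\omega(X_H,\cdot)=-dH$, so that $\dot\theta=\partial_pH$. For an open surface $U$, we denote by $\Ham_c(U)$ the group of time-one maps of Hamiltonians compactly supported in $U$.

Let $\G$ be the group of all lifts to $(0,\infty)\times\R$ of the elements of $\Homeo(\R^2,\omega)$ that fix $0$. It is a topological group for the compact-open topology. The deck transformation $T(p,\theta)=(p,\theta+1)$ is central in $\G$. We write the elements of $\G$ as
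\[\varphi(p,\theta)=\big(P_\varphi(p,\theta),\,\theta+\Delta_\varphi(p,\theta)\big),\]
where $P_\varphi$ and $\Delta_\varphi$ are functions on $\A$. The formula for $\tau_h$ defines an element of $\G$, and $T=\tau_h$ for $h(p)=p$. By lifting isotopies, we regard $\Ham_c(\A)$ as a subgroup of $\G$. This subgroup is dense, by Lemma \ref{lem:approx}.

Every $\varphi\in\Homeo(\R^2,\omega)$ agrees outside a compact set with an element that fixes $0$: compose it with a compactly supported map sending $\varphi(0)$ to $0$. We call a lift $\widehat\varphi\in\G$ of such an element a \emph{representative} of $\varphi$. Say that $\kappa\in\G$ is \emph{trivial at infinity} if it is the identity for large $p$. Two representatives of the same map differ by $T^j\kappa$, where $j\in\Z$ and $\kappa$ is trivial at infinity.

Suppose that $\pi_1(\Sigma_g)$ acts on the plane, with standard generators acting by $\alpha_i,\beta_i\in\Homeo(\R^2,\omega)$. Then
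\begin{equation}\label{eq:euler}
\prod_{i=1}^g[\widehat\alpha_i,\widehat\beta_i]=T^e\kappa
\end{equation}
with $\kappa$ trivial at infinity. Up to a sign convention, $e$ is the Euler number of the action \cite{Cal04}. It is multiplied by $n$ when $\Sigma_g$ is replaced by a connected cover of degree $n$.

\subsection{Quasimorphisms}

A real function $q$ on a group is a \emph{quasimorphism} if its \emph{defect}
\[D=\sup_{f,f'}|q(ff')-q(f)-q(f')|\]
is finite. It is \emph{homogeneous} if $q(f^n)=nq(f)$ for all $n\in\Z$. For any quasimorphism $q$, the limit $\lim_n q(f^n)/n$ exists and defines a homogeneous quasimorphism.

We use the following standard facts about a homogeneous quasimorphism $q$ of defect $D$; see \cite[Section 2.2]{scl}. It is invariant under conjugation and additive on commuting elements. It vanishes on every subgroup on which it is bounded. Finally,
\begin{equation}\label{eq:comm}
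\Big|q\Big(\prod_{i=1}^g[f_i,f_i']\Big)\Big|\leq(2g-1)D.
\end{equation}

\section{Spectral invariants of circles and links}\label{sec:spec}

\subsection{One circle in the punctured plane}\label{sec:one}

Fix $s>0$ and let $L_s=\{p=s\}$. The shift $p\mapsto p-s$ identifies $\A$ with an open subset of $T^*S^1$, and $L_s$ with the zero section.

Let $H$ be a Hamiltonian compactly supported in $\A$, with time-one map $\psi$. A \emph{chord} is an orbit of $H$, defined on $[0,1]$, with both ends on $L_s$. We identify it with its initial point $x$. Its action is
\begin{equation}\label{eq:action}
\mathcal A_s(x)=\int_0^1\big(H_t-(p-s)\dot\theta\big)\,dt=s\,\Delta_\psi(x)-F_\psi(x).
\end{equation}
Here $F_\psi=\int_0^1(p\dot\theta-H_t)\,dt$, which is the primitive of $\psi^*(p\,d\theta)-p\,d\theta$ that vanishes near $p=0$.

Suppose that $\psi(L_s)$ is transverse to $L_s$. The chords then generate a $\Z$-graded Floer complex $(V(H),\partial_0)$ over $\mathbb F_2$. The differential lowers the degree by one and decreases the action. Continuation maps identify the homology with $H_*(S^1;\mathbb F_2)$. The action of a chain is the largest action of its chords. Let $\ell_s^-$ and $\ell_s^+$ be the least actions of cycles representing the point class and the fundamental class, respectively. These numbers extend by continuity to all $H$.

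\begin{prop}[{\cite[Section 2]{MVZ}}]\label{prop:MVZ}
The numbers $\ell_s^-\leq\ell_s^+$ depend only on $\psi\in\Ham_c(\A)$, and satisfy:
\begin{itemize}
\item (Spectrality) each is the action of a chord;
\item (Lipschitz) changing $H$ to $H'$ changes each by at most $\int_0^1\max|H_t-H'_t|\,dt$;
\item (Subadditivity) $\ell_s^+(\varphi\psi)\leq\ell_s^+(\varphi)+\ell_s^+(\psi)$;
\item (Duality) $\ell_s^+(\psi^{-1})=-\ell_s^-(\psi)$.
\end{itemize}
\end{prop}

We set $\nu_s(\psi)=\lim_n\ell_s^+(\psi^n)/n$. As $\ell_s^+$ is subadditive and $\ell_s^-$ is superadditive,
\begin{equation}\label{eq:between}
\ell_s^-\leq\nu_s\leq\ell_s^+.
\end{equation}
By spectrality, $\nu_s(\tau_h)=h(s)$ whenever $h$ has compact support.

\subsection{Links on the sphere}

View the sphere of area $1$ as $[0,1]\times\R/\Z$ with its two boundary circles collapsed, with the form $dp\wedge d\theta$. The circles $\{p=j/(k+1)\}$, for $1\leq j\leq k$, form a monotone link. We need its quasimorphism only for Theorem \ref{thm:MW}(ii).

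\begin{prop}[{\cite[Theorems 7.6, 7.7]{CGHMSS22}, \cite{CGHMSSsub}}]\label{prop:link}
For each $k\geq1$, there is a homogeneous quasimorphism $\mu_k\colon\Ham(S^2)\to\R$ of defect at most $2/k$ with the following property. If $H$ generates $\varphi$, and $H_t$ equals a constant $c_j$ on the $j$-th circle for all $t$ and $j$, then
\[\mu_k(\varphi)=\frac1k\sum_{j=1}^kc_j-\int_0^1\!\!\int_{S^2}H_t\,\omega\,dt.\]
\end{prop}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Prolegomena}

Theorems \ref{thm:perfect} and \ref{thm:MW}(i) follow from the next statement.

\begin{prop}\label{prop:r}
For all $0<a<b$, the difference $\nu_b-\nu_a$ extends to a homogeneous quasimorphism $r_{a,b}\colon\G\to\R$ of defect at most $a+b$, such that:
\begin{enumerate}[label=(\roman*)]
\item $r_{a,b}$ vanishes on the subgroup of elements that are the identity on $[a,b]\times\R$;
\item $r_{a,b}(\tau_h)=h(b)-h(a)$ for every smooth $h$, and in particular $r_{a,b}(T)=b-a$.
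\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:perfect}]
Choose a representative $\widehat\varphi$ of each $\varphi\in\Homeo(\R^2,\omega)$, taking the twist itself when $\varphi=\tau_h$. Set
\[\rho_a(\varphi)=\frac1a\,r_{a,2a}(\widehat\varphi).\]
The quasimorphism $r_{a,2a}/a$ has defect at most $3$ and equals $1$ on $T$.

Given $\varphi$ and $\varphi'$, write $\widehat{\varphi\varphi'}=\widehat\varphi\,\widehat{\varphi'}\,T^j\kappa$ with $\kappa$ trivial at infinity. For large $a$, we have $r_{a,2a}(\kappa)=0$ by Proposition \ref{prop:r}(i). Hence
\[|\rho_a(\varphi\varphi')-\rho_a(\varphi)-\rho_a(\varphi')|\leq 6+|j|\qquad\text{for all large }a.\]
So $\varphi\mapsto(a\mapsto\rho_a(\varphi))$ is a homomorphism to the group of functions of $a$, taken modulo those that are bounded near infinity. By Proposition \ref{prop:r}(ii), it sends $\tau_h$ to the class of
\[a\mapsto\frac{h(2a)-h(a)}{a}.\]

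Restricting to $a=4^n$ gives a homomorphism to $\R^\N/\ell^\infty$. The values of $h$ at the powers of $2$ can be prescribed freely, with $h=0$ near $p=0$. This homomorphism is therefore surjective on smooth twists.

If $\tau_h$ is a product of commutators, its class is zero. Then $|h(2a)-h(a)|\leq Ca$ for some $C$ and all large $a$. Summing over dyadic scales gives $h(p)=O(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MW}(i)]
Take $a$ so large that the element $\kappa$ in \eqref{eq:euler} is the identity for $p\geq a$. Since $T$ is central, $r_{a,b}(T^e\kappa)=e(b-a)$. By \eqref{eq:comm},
\[|e|(b-a)\leq(2g-1)(a+b).\]
Letting $b\to\infty$ gives $|e|\leq 2g-1$. Apply this to a connected cover of degree $n$, which has genus $n(g-1)+1$. We get $n|e|\leq n(2g-2)+1$ for all $n$, so $|e|\leq2g-2$.

Conversely, every integer in this range is the Euler number of a homomorphism to $\mathrm{PSL}_2(\R)$ \cite{Gol}. This group acts by isometries on the hyperbolic plane, which is symplectomorphic to $(\R^2,\omega)$.
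\end{proof}

Proposition \ref{prop:r} rests on two lemmas, proved in Section \ref{sec:neck}. The essential point of the first is that the bound does not depend on the support of $\psi$.

\begin{lemma}\label{lem:neck}
For all $s>0$ and $\psi\in\Ham_c(\A)$, we have $\ell_s^+(\psi)\leq\ell_s^-(\psi)+s$.
\end{lemma}

\begin{lemma}\label{lem:rot}
For all $0<a<b$ and $\psi\in\Ham_c(\A)$, we have
\[|\ell_b^+(\psi)-\ell_a^+(\psi)|\leq(b-a)\max_{a\leq p\leq b}|\Delta_\psi|.\]
\end{lemma}

\subsection{Proof of Proposition \ref{prop:r}}

We first bound the defect for a single circle.

\begin{lemma}\label{lem:defect}
The function $\nu_s$ is a homogeneous quasimorphism on $\Ham_c(\A)$ of defect at most $s$, and $\ell_s^+-s\leq\nu_s\leq\ell_s^+$.
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{eq:between} and Lemma \ref{lem:neck}. By subadditivity, duality and Lemma \ref{lem:neck},
\[\ell_s^+(\varphi)+\ell_s^+(\psi)\geq\ell_s^+(\varphi\psi)\geq\ell_s^+(\varphi)+\ell_s^-(\psi)\geq\ell_s^+(\varphi)+\ell_s^+(\psi)-s.\]
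Thus $\ell_s^+$ is a quasimorphism, and $\nu_s$ is a homogeneous one.

Now write $(\varphi\psi)^n=\psi_1\cdots\psi_n\varphi^n$, where $\psi_j=\varphi^j\psi\varphi^{-j}$. Conjugation invariance gives $\ell_s^+(\psi_j)\leq\nu_s(\psi)+s$. Hence
\[\ell_s^+\big((\varphi\psi)^n\big)\leq n\big(\nu_s(\psi)+s\big)+\ell_s^+(\varphi^n).\]
Dividing by $n$ and passing to the limit, we get $\nu_s(\varphi\psi)\leq\nu_s(\varphi)+\nu_s(\psi)+s$. The same inequality for the inverses gives the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:r}]
Put $r=\nu_b-\nu_a$ and $D=a+b$. By Lemma \ref{lem:defect}, $r$ is a homogeneous quasimorphism on $\Ham_c(\A)$ of defect at most $D$. Lemmas \ref{lem:rot} and \ref{lem:defect} give
\begin{equation}\label{eq:local}
|r(\psi)|\leq(b-a)\max_{a\leq p\leq b}|\Delta_\psi|+D.
\end{equation}

Let $\psi_n\in\Ham_c(\A)$ converge to $\varphi\in\G$. For fixed $N$, the elements $\psi_m^{-N}\psi_n^N$ tend to the identity as $m,n\to\infty$. By \eqref{eq:local},
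\[N|r(\psi_n)-r(\psi_m)|\leq|r(\psi_m^{-N}\psi_n^N)|+D\leq2D+o(1).\]
As $N$ is arbitrary, the sequence $r(\psi_n)$ is Cauchy. Interlacing two sequences shows that its limit depends only on $\varphi$. We call this limit $r_{a,b}(\varphi)$. Homogeneity, the bound on the defect and inequality \eqref{eq:local} all pass to the limit.

On the subgroup in (i), we have $|r_{a,b}|\leq D$ by \eqref{eq:local}. So $r_{a,b}$ vanishes there. For (ii), approximate $\tau_h$ by twists $\tau_{h_n}$, where $h_n$ has compact support and equals $h$ on $[1/n,n]$. Then $r(\tau_{h_n})=h(b)-h(a)$ for large $n$.
\end{proof}

\subsection{The case of finite area}

We now combine a link with many components and one small circle around the end of the disc. Both quasimorphisms have small defect, and their difference detects the Euler number.

\begin{proof}[Proof of Theorem \ref{thm:MW}(ii)]
After scaling, we may assume by \cite{GS} that the disc is $U=\{p>0\}\subset S^2$. Its end is at $p=0$. Let $w$ be the pole $p=1$, so that $U\setminus\{w\}=\{0<p<1\}\subset\A$. Let $\alpha_i,\beta_i$ be the images of the standard generators.

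\medskip\noindent\textbf{Cutting off the action.}
For each $f$ among the $\alpha_i,\beta_i$, fix $\kappa_f\in\Ham_c(U)$ with $\kappa_ff(w)=w$. Let $\eta>0$ be small. By isotopy extension and Moser's argument, there is $f'\in\Ham_c(U)$ equal to $f$ on $\{p\geq\eta\}$. By Lemma \ref{lem:approx}(i), there is $f''\in\Ham_c(U\setminus\{w\})$ equal to $\kappa_ff'$ on $\{p\leq1/2\}$. Set
\[\Psi'=\prod_{i=1}^g[\alpha_i',\beta_i'],\qquad\Psi''=\prod_{i=1}^g[\alpha_i'',\beta_i''].\]

The maps $f''(f')^{-1}$ are supported in a compact subset of $U$ that does not depend on $\eta$. The words involved have a fixed length. So there is $s_0\in(0,1/2)$ such that, for all small $\eta$, the two words agree letter by letter on $\{0<p\leq s_0\}$.

Fix $k\geq1$, $s\in(0,s_0)$ and $0<\delta<\min(s,1/(k+1))$. Take $\eta$ so small that, on $\{p\geq\delta/2\}$, the word $\Psi'$ agrees letter by letter with $\prod[\alpha_i,\beta_i]=\mathrm{id}$. Then $\Psi'$ is compactly supported in $\{0<p<\delta\}$. Commutators do not depend on the choice of lifts. Therefore the lift of $\Psi''$ equals $T^e$ over $\{\delta\leq p\leq s_0\}$, where $e$ is the Euler number up to sign.

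\medskip\noindent\textbf{Evaluating the two quasimorphisms.}
A compactly supported area-preserving diffeomorphism of an open annulus is Hamiltonian if and only if its Dehn twist number and its flux both vanish. Hence $\Psi'=\tau_h\chi$, where $\chi\in\Ham_c(\{0<p<\delta\})$, $h=0$ near $p=0$, and
\[h(p)=ep+c\quad\text{on }[\delta,1]\]
for some $c\in\R$. Thus $\Psi'$ is generated by a Hamiltonian $H$ with compact support in $U$ that equals $ep+c$ on $\{p\geq\delta\}$.

The integral of $H$ is the Calabi invariant of $\Psi'$. It vanishes, because $\Psi'$ is a product of commutators in $\Ham_c(U)$. Proposition \ref{prop:link} gives
\[\mu_k(\Psi')=\tfrac e2+c.\]

On the other hand, $\Psi''$ fixes $L_s$ pointwise. By \eqref{eq:action}, the actions of its chords depend only on its restriction to $\{0<p\leq s\}$, where it equals $\tau_h\chi$. So they are all equal to $h(s)$. Likewise, the chords of $(\Psi'')^n$ all have action $nh(s)$. By spectrality,
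\[\nu_s(\Psi'')=es+c.\]

The unknown constant $c$ cancels in the difference. By \eqref{eq:comm}, Proposition \ref{prop:link} and Lemma \ref{lem:defect},
\[|e|\Big(\frac12-s\Big)=|\mu_k(\Psi')-\nu_s(\Psi'')|\leq(2g-1)\Big(\frac2k+s\Big).\]
Letting $k\to\infty$ and $s\to0$ gives $e=0$.
\end{proof}

\section{Strips crossing the neck and constraints on the action}\label{sec:neck}

\subsection{Proof of Lemma \ref{lem:neck}}

By the Lipschitz property, we may assume that $\psi(L_s)$ is transverse to $L_s$. Let $H$ generate $\psi$.

\medskip\noindent\textbf{Filling in the origin.}
In $\R^2$, the circle $L_s$ is a monotone Lagrangian with minimal Maslov number $2$. We use its Floer complex over $\mathbb F_2$, with the Novikov variable set to $1$ \cite{Oh,BC}. Its underlying vector space is again $V(H)$, but its differential $\partial$ counts all strips of index $1$ in $\R^2$.

We need three standard facts: $\partial^2=0$; continuation maps are chain maps; and the homology does not depend on the compactly supported Hamiltonian on $\R^2$. In the first identity, the Maslov $2$ discs on the two sides of a strip cancel. Since $L_s$ is displaceable in $\R^2$, the homology of $\partial$ is zero.

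\medskip\noindent\textbf{Sorting the strips.}
Choose a small disc $B$ around $0$, disjoint from $L_s$ and from the support of $H$. Its boundary is our neck. Take almost complex structures that are standard on $B$ and outside a compact set, and generic elsewhere. A strip $u$ is holomorphic on $u^{-1}(B)$, and its boundary and its asymptotic chords avoid $B$. It therefore has the same degree $n(u)\geq0$ over all points of $B$, and $n(u)=0$ if and only if $u$ avoids $B$.

For a strip $u$ from $x$ to $y$, the index and the energy are
\begin{align}
\operatorname{ind}(u)&=\deg x-\deg y+2n(u),\label{eq:index}\\
0\leq E(u)&=\mathcal A_s(x)-\mathcal A_s(y)+s\,n(u).\label{eq:energy}
\end{align}
Formula \eqref{eq:index} holds because the frame $(\partial_p,\partial_\theta)$, which defines the grading, turns once around the origin. Formula \eqref{eq:energy} is Stokes' theorem: as a current on $\R^2$, the differential of $(p-s)\,d\theta$ is $\omega-s\delta_0$.

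We obtain a finite decomposition
\[\partial=\partial_0+\partial_1+\partial_2+\cdots,\]
where $\partial_n$ counts the strips with $n(u)=n$. By \eqref{eq:index}, the map $\partial_n$ has degree $2n-1$. The strips counted by $\partial_0$ stay in a compact annulus, so $\partial_0$ is the differential of Section \ref{sec:one}. The degree $0$ part of the identity $\partial^2=0$ reads
\[\partial_0\partial_1+\partial_1\partial_0=0.\]
Hence $\partial_1$ induces a map
\[(\partial_1)_*\colon H_0(V(H),\partial_0)\to H_1(V(H),\partial_0).\]

\medskip\noindent\textbf{Comparison with a model.}
Let $K$ be a $C^2$-small Hamiltonian, supported away from $B$ and equal to $\varepsilon\cos2\pi\theta$ near $L_s$. It has two chords, $x_-$ of degree $0$ and $x_+$ of degree $1$. The homology of $\partial_0$ has rank $2$, so $\partial_0=0$ on $V(K)$. The homology of $\partial$ vanishes, so $\partial\neq0$. For degree reasons, the only possibility is
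\[\partial_1x_-=x_+.\]

Join $H$ to $K$ by a homotopy supported away from $B$. The continuation map decomposes in the same way as $\Phi=\Phi_0+\Phi_1+\cdots$. Here $\Phi_n$ has degree $2n$, and $\Phi_0$ is the continuation map of Section \ref{sec:one}. The degree $1$ part of the identity $\Phi\partial=\partial\Phi$ reads
\[\Phi_0\partial_1+\partial_1\Phi_0=\partial_0\Phi_1+\Phi_1\partial_0.\]
So $(\partial_1)_*$ commutes with the continuation isomorphism. It sends the point class to the fundamental class for $K$, and therefore also for $H$.

\medskip\noindent\textbf{The inequality.}
Let $z\in V(H)$ be a $\partial_0$-cycle of action $\ell_s^-(\psi)$ representing the point class. Then $\partial_1z$ is a $\partial_0$-cycle representing the fundamental class. By \eqref{eq:energy}, its action is at most $\ell_s^-(\psi)+s$. This proves the lemma.\qed

\subsection{Proof of Lemma \ref{lem:rot}}

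Let $N=\{a\leq p\leq b\}$. We first reduce to the case where $0$ is a regular value of $P_\psi-p$ near $N$. For small $v\in\R^2$, let $\chi_v$ be the time-one map of
\[\beta(p)\,(v_1\cos2\pi\theta+v_2\sin2\pi\theta),\]
where the cut-off function $\beta$ equals $1$ near $\psi(N)$. Near $\psi(N)$, the map $\chi_v$ preserves $\theta$ and adds $2\pi(v_1\sin2\pi\theta-v_2\cos2\pi\theta)$ to $p$. So $(v,x)\mapsto P_{\chi_v\psi}(x)-p(x)$ is a submersion for $x$ near $N$. By Sard's theorem, $\chi_v\psi$ has the required property for almost every small $v$. Moreover, $\Delta_{\chi_v\psi}=\Delta_\psi$ on $N$, and $\ell_s^+(\chi_v\psi)\to\ell_s^+(\psi)$ as $v\to0$. This completes the reduction.

The set $Z=\{P_\psi=p\}$ is now a smooth curve near $N$. By \eqref{eq:action}, a point $x\in Z$ is a chord of $L_{p(x)}$ with action $(p\Delta_\psi-F_\psi)(x)$. Along $Z$, we have
\[dF_\psi=P_\psi\,d(\theta+\Delta_\psi)-p\,d\theta=p\,d\Delta_\psi,\]
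and hence
\begin{equation}\label{eq:deriv}
d(p\Delta_\psi-F_\psi)=\Delta_\psi\,dp.
\end{equation}

The function $s\mapsto\ell_s^+(\psi)$ is Lipschitz, by Proposition \ref{prop:MVZ} applied to the translates of $H$ in the variable $p$. So almost every $s\in(a,b)$ is both a point of differentiability of this function and a regular value of $p|_Z$.

Near such a value, $Z$ is a finite union of smooth arcs $s'\mapsto x_i(s')\in L_{s'}$. By spectrality, there is an index $i$ such that $\ell_{s'}^+(\psi)=\mathcal A_{s'}(x_i(s'))$ along a sequence $s'\to s$ with $s'\neq s$. By continuity, this also holds at $s$. Then \eqref{eq:deriv} gives
\[\frac{d}{ds}\ell_s^+(\psi)=\Delta_\psi(x_i(s)).\]
Integrating over $[a,b]$ proves the lemma.\qed

\section{Some consequences and discussions}\label{sec:conseq}

\begin{proof}[Proof of Corollary \ref{coro:flows}]
Let $X$ be the vector field, $\Omega$ the invariant volume form and $M$ the manifold. The orbit space $\mathcal O$ of the lifted flow is a plane. The form $\iota_X\Omega$ descends to an area form on $\mathcal O$ that is invariant under $\pi_1(M)$. By \cite{GS}, $\mathcal O$ is symplectomorphic to $(\R^2,\omega)$ or to a disc of finite area.

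The projection $\widetilde M\to\mathcal O$ defines a section of the flat bundle $(\widetilde M\times\mathcal O)/\pi_1(M)\to M$. Along this section, the vertical tangent bundle is $TM/\langle X\rangle$. These two plane bundles therefore have the same Euler class. By Theorem \ref{thm:MW}, its value on a surface of genus $g\geq1$ is at most $2g-2$ in absolute value. It vanishes on spheres, since $\widetilde M$ is contractible.
\end{proof}

Theorem \ref{thm:perfect} also applies to familiar mechanical systems. Call a \emph{shear} any conjugate, in $\Homeo(\R^2,\omega)$, of a map $(x,y)\mapsto(x,y+f(x))$ with $f$ continuous.

\begin{coro}
The time-one map of the quartic oscillator $H=y^2+x^4$ is not a finite composition of shears.
\end{coro}

\begin{proof}
Every continuous $f$ can be written as $f(x)=u(x+1)-u(x)$ with $u$ continuous. So every shear is a commutator. The set $\{H\leq E\}$ has area $cE^{3/4}$ for some $c>0$. Action-angle coordinates thus conjugate the time-one map, in $\Homeo(\R^2,\omega)$, to the twist with $h(p)=(p/c)^{4/3}$. By Theorem \ref{thm:perfect}, this twist is not a product of commutators.
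\end{proof}

Theorem \ref{thm:perfect} depends on the fact that area cannot flow out through the single end of the plane. On the cylinder $\R\times\R/\Z$, every twist is the commutator of another twist with the translation $p\mapsto p+1$.

We have not determined the abelianisation of $\Diff(\R^2,\omega)$, and we have proved Theorem \ref{thm:MW}(ii) only for diffeomorphisms. We also do not know the converse of the last assertion of Theorem \ref{thm:perfect}.

\begin{ques}
Is every smooth twist with $h(p)=O(p)$ a product of commutators in $\Diff(\R^2,\omega)$?
\end{ques}

Finally, our proof uses that a point has real codimension two, so that strips meet it positively. It says nothing about higher dimensions.

\begin{ques}
Is the group of all symplectomorphisms of $\R^{2n}$ perfect for $n\geq2$?
\end{ques}

\section{Annex}

We prove here the approximation statement used in Sections \ref{sec:prelim} and \ref{sec:proof}.

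\begin{lemma}\label{lem:approx}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $U$ be the plane or an open disc, and let $\psi\in\Ham_c(U)$ fix a point $w$. For every neighbourhood $W$ of $w$, some element of $\Ham_c(U\setminus\{w\})$ agrees with $\psi$ outside $W$.
\item The subgroup $\Ham_c(\A)$ is dense in $\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\psi_t$ be a compactly supported Hamiltonian isotopy from the identity to $\psi$. Choose a closed disc in $U$ containing the loop $\psi_t(w)$. As $x$ ranges over this disc, choose a smooth family $\sigma_x\in\Ham_c(U)$ with $\sigma_x(w)=x$ and $\sigma_w=\mathrm{id}$. The isotopy $\sigma_{\psi_t(w)}^{-1}\psi_t$ ends at $\psi$ and fixes $w$ at all times. Multiply its Hamiltonian by a function that vanishes near $w$ and equals $1$ outside a small disc around $w$. If this disc is small enough, the orbits starting outside $W$ never meet it, so they are unchanged.

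(ii) Let $\varphi\in\G$, and let $N=\{a\leq p\leq b\}$ be a compact annulus. By the theorems of Schoenflies and of Oxtoby and Ulam \cite{OU}, the underlying map agrees on $\{p\leq b\}$ with a compactly supported area-preserving homeomorphism of $\R^2$. Such a homeomorphism is a uniform limit of elements of $\Ham_c(\R^2)$; see \cite{Sik} and \cite[Section 2.1]{CGHMSSsub}.

After a $C^0$-small correction, the approximating map fixes $0$. By (i), we can replace it with some $\psi\in\Ham_c(\A)$ without changing it on $N$. Over $N$, the lift of $\psi$ is then uniformly close to $T^j\varphi$ for some $j\in\Z$. Take a compactly supported $h$ with $h(p)=-jp$ near $\psi(N)$. Then $\tau_h\psi\in\Ham_c(\A)$ is uniformly close to $\varphi$ over $N$.
\end{proof}

\end{document}
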